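\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\begin{document}

\title{Random Sampling of Sparse Exponential Sums\\ without a Frequency Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider sums of $M$ exponentials on an interval, with unknown real frequencies in $[-q,q]$ that may lie arbitrarily close together. We show that $CM\log(M+q)$ random samples from the Chebyshev distribution preserve the $L^2$-norms of all such sums simultaneously. Hence they determine every such sum stably under noise. For $q\ge M^{1+\gamma}$ no choice of points achieves a smaller order. The proof has two parts. The first is a sharp inequality for the local Fourier $\ell^1$-norms of an exponential sum up to the endpoints. The second is a restricted isometry estimate with a single logarithm for arbitrary frequency sets on the torus, which rests on additive combinatorics.
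\end{abstract}

\section{Introduction}

Following Cand\`es, Romberg and Tao \cite{CRT}, Rauhut \cite{Rau} proved that a trigonometric polynomial with $M$ non-zero coefficients out of $D$ can be recovered from $CM\log D$ random samples. Two assumptions limit this result. The polynomial is fixed before the points are drawn, and its frequencies are integers. The frequencies of a physical signal lie on no grid. When they cluster, the exponentials are almost linearly dependent, and the coefficients may be huge although the signal is small.

This paper removes both assumptions and keeps the order of the number of samples. A single random set of $CM\log(M+q)$ points works for all sums of $M$ exponentials with real frequencies in $[-q,q]$. A difficulty is that such a sum can concentrate near an endpoint at many scales. Treating the scales separately would lose a factor $\log M$. Existing restricted isometry estimates would lose another one, so we also prove an estimate of the optimal order on the torus.

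Let us describe earlier work. Chen, Kane, Price and Song \cite{CKPS} showed that a number of samples polynomial in $M$ and $\log q$ suffices without a frequency gap. Chen and Price \cite{CP} obtained $O(M^4\log^3M+M^2\log^2M\log q)$ samples, and Song, Sun, Weinstein and Zhang \cite{SSWZ} gave a fast algorithm with about $M^4$ samples. All sample bounds for this problem of which we are aware are at least quadratic in $M$. For denoising from complete data, Ostrovskii \cite{Ost} obtained nearly linear bounds. The averaged reproducing kernel with which we begin is taken from his work.

For integer frequencies, the restricted isometry bounds of Cand\`es and Tao \cite{CT}, Rudelson and Vershynin \cite{RV}, and Haviv and Regev \cite{HR} were recently improved by Burstein, Iosevich and Krause \cite{BIK} to $M\log(2M)\log(2eD/M)$ rows of a flat unitary matrix. This is sharp for Walsh matrices, whereas $M\log D$ has been conjectured for the cyclic Fourier transform, see \cite{BLLMR}. From \cite{BIK} we use the idea of charging the corrections of an approximation at all amplitudes to one convex potential.

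Section \ref{sec:results} states the results. Section \ref{sec:proof} contains the proofs and ends with remarks on the discrete Fourier transform.

\section{Description of the Main Results}\label{sec:results}

\subsection{The Setting}

For $M\in\mathbb N$ and $q\ge1$ let $\mathcal E_q(M)$ be the set of functions
\[
f(t)=\sum_{m=1}^M c_me^{i\xi_mt},\qquad c_m\in\mathbb C,\quad \xi_m\in[-q,q].
\]
We sample them at independent points $t_1,\dots,t_N\in[-1,1]$ with the Chebyshev density $\nu(t)=\pi^{-1}(1-t^2)^{-1/2}$.

We also consider trigonometric polynomials $f=\sum_{a\in\Gamma}\hat f(a)e_a$ on $\T^d=(\mathbb R/\Z)^d$. Here $e_a(x)=e^{2\pi ia\cdot x}$, and $\Gamma\subset\Z^d$ is any set of $D\ge3$ frequencies. We put $\|f\|_A=\sum_a|\hat f(a)|$ and sample at independent uniform points $x_1,\dots,x_N\in\T^d$.

\subsection{The Main Theorems}

\begin{theorem}\label{thm:gap}
There is an absolute constant $C$ such that the following holds for $0<\delta,\epsilon\le1/2$. If
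\[
N\ge C\delta^{-2}M\log\frac{M+q}{\delta\epsilon},
\]
then with probability at least $1-\epsilon$ every $f\in\mathcal E_q(M)$ satisfies
\begin{equation}\label{eq:main}
(1-\delta)\int_{-1}^1|f|^2\le\frac1N\sum_{k=1}^N\frac{|f(t_k)|^2}{\nu(t_k)}\le(1+\delta)\int_{-1}^1|f|^2 .
\end{equation}
\end{theorem}

Write $\|f\|_N^2$ for the middle term. Applying the theorem to differences, which lie in $\mathcal E_q(2M)$, gives uniform and stable recovery.

\begin{corollary}
If $N\ge CM\log((M+q)/\epsilon)$, then the following holds with probability at least $1-\epsilon$. For all $f\in\mathcal E_q(M)$ and all data $y=f+w$, every $g\in\mathcal E_q(M)$ with $\|y-g\|_N\le2\|w\|_N$ satisfies $\|f-g\|_{L^2[-1,1]}\le5\|w\|_N$.
\end{corollary}

For a fixed noise function $w$ one has $\E\|w\|_N^2=\int_{-1}^1|w|^2$. Our second theorem is the estimate on the torus.

\begin{theorem}\label{thm:torus}
There is an absolute constant $C$ such that, with probability at least $1-\epsilon$, all $f$ with frequencies in $\Gamma$ satisfy
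\[
\Big|\frac1N\sum_{k=1}^N|f(x_k)|^2-\|f\|_2^2\Big|
\le C\|f\|_A\|f\|_2\sqrt{\frac{\log(D/\epsilon)}N}+C\|f\|_A^2\frac{\log(D/\epsilon)}N .
\]
In particular, the restricted isometry constant of order $M$ is at most $\delta<1$ as soon as $N\ge C'\delta^{-2}M\log(D/\epsilon)$.
\end{theorem}

\begin{remark}
(a) The frequencies in $\pi\Z$ are orthogonal on $[-1,1]$. By the lower bound for restricted isometries in \cite{FPRU}, any weighted point set satisfying \eqref{eq:main} with $\delta\le1/3$, $M\ge2$ and $q\ge CM$ has at least $cM\log(q/M)$ points. So for fixed $\delta,\epsilon$ and $q\ge M^{1+\gamma}$, Theorem \ref{thm:gap} is optimal up to a factor depending on $\gamma$.

(b) By Theorem \ref{thm:torus} and \cite{Can}, the number of samples in \cite{Rau} lets Basis Pursuit recover all $M$-sparse trigonometric polynomials at once.

(c) Theorem \ref{thm:gap} concerns the number of samples only. We do not give a fast algorithm for fitting clustered frequencies.
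\end{remark}

\section{Proof of the Main Results}\label{sec:proof}

The constants in $\ls$, $\asymp$ and $O(\cdot)$ are absolute. We write $L=\log D$, and $|S|$ for measure or cardinality. A dyadic number is an integer power of $2$. The $\varepsilon_k$ are independent random signs. Both theorems rest on the following estimate.

\begin{proposition}\label{prop:key}
For $p\ge L$,
\[
\Big\|\sup_{f\ne0}\frac{|\sum_{k\le N}\varepsilon_k|f(x_k)|^2|}{\|f\|_A\|f\|_2\sqrt{Np}+\|f\|_A^2\,p}\Big\|_p\ls1 .
\]
\end{proposition}

Theorem \ref{thm:torus} follows by symmetrization and Markov's inequality with $p=\log(D/\epsilon)$. We next deduce Theorem \ref{thm:gap}. The proposition is proved in Sections \ref{sec:desc}--\ref{sec:key}.

\subsection{Analysis near the endpoints}

We shift the interval to $[0,2]$ and study the endpoint $0$.

\begin{lemma}\label{lem:end}
Let $f\in\mathcal E_q(M)$ and $\int_0^2|f|^2=1$. For dyadic $\eta\le1$ there are functions $W_\eta$ such that $f(t)=\int W_\eta(\xi)e^{i\xi t}d\xi$ for $\eta/8\le t\le3/2$, and
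\[
\sum_\eta\sqrt\eta\,\|W_\eta\|_1^2\ls M,\qquad \|W_\eta\|_1\ls M,\qquad
\int_{|\xi|>R}|W_\eta|\ls M^3R^{-1/2}\quad(R\ge2q).
\]
\end{lemma}

\begin{proof}
We say that $m(\xi)=\int e^{i\xi s}d\mu(s)$ has spectrum in $I$ if $\mu$ is supported in $I$. If $m=1$ at all frequencies of $f$, then $f(t)=\int f(t+s)d\mu(s)$.

Let $P$ be the projection of $L^2[0,1/4]$ onto the span of the $e^{i\xi_mt}$, and put $a(\xi)=1-4\|Pe^{i\xi\cdot}\|^2$. Then $0\le a\le1$ and $a(\xi_m)=0$. Expanding $P$ in an orthonormal basis shows that $a$ has spectrum in $[-1/4,1/4]$ and that $\int(1-a)\le8\pi M$.

Call a unit interval $[n,n+1]$ bad if $a<1/2$ somewhere on it. Since $|a'|\le1/4$ by Bernstein's inequality, there are $O(M)$ bad intervals. They form maximal runs $I_c$ of lengths $n_c$. At an endpoint of $I_c$ we have $a\ge1/2$, and $|a(z)|\le e^{n_c}$ in the disc of radius $4n_c$ around it. Jensen's formula and Harnack's inequality therefore give $\int_{I_c}u\ls n_c^2$ for $u=-\frac12\log a$. Write $u=u_1+u_2$, where $u_2$ is the restriction to the runs. Then $\|u_1\|_1\ls M$ and $\|u\|_1\ls M^2$.

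Define the outer function
\[
b(z)=\exp\Big(-\frac i\pi\int\frac{u(x)}{z-x}\,dx\Big),\qquad \oper\!\operatorname{Im}z>0,
\]
and likewise $b_1,b_2$ from $u_1,u_2$, so that $b=b_1b_2$. On the real line $|b|^2=a$, and $b$ has spectrum in $[0,1/4]$. This is the Fej\'er--Riesz factorization: $e^{i\xi/4}\bar b=e^{i\xi/4}a/b$ is bounded and of Smirnov class, hence in $H^\infty$. The weak type $(1,1)$ of the Hilbert transform gives
\[
\|1-b_1\|_2^2\ls M,\qquad \|1-b\|_2^2\ls M^2 .
\]

Put $\tau=1$ on the runs and $\tau(\xi)=\min\{1,\int u_2(x)(x-\xi)^{-2}dx\}$ elsewhere. For $s\le1$, the integral of $\tau$ outside the $n_c/\sqrt s$-neighbourhoods of the $I_c$ is $O(M\sqrt s)$. Hence
\begin{equation}\label{eq:tau}
|\{\tau>s/2\}|\ls M/\sqrt s .
\end{equation}
If $\tau(\xi)<1$, then $|b_2(\xi)|=1$ and $|b_2(\xi+iy)-b_2(\xi)|\le y\tau(\xi)$. So the Poisson integral of $|b_2-b_2(\xi)|^2$ at $\xi+iy$ is at most $2y\tau(\xi)$. Let $K_\eta$ be the Fej\'er kernel with spectrum in $[-\eta/8,\eta/8]$. It is bounded by a constant times the Poisson kernel at height $1/\eta$. Therefore
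\begin{equation}\label{eq:btwo}
|b_2-K_\eta*b_2|\ls\min\{1,\sqrt{\tau/\eta}\}.
\end{equation}
The multiplier $m_\eta=1-b\,\overline{K_\eta*b}$ equals $1$ at the $\xi_m$ and has spectrum in $[-\eta/8,1/4]$. It satisfies $\|m_\eta\|_2\ls M$ and $|m_\eta|\le(1-a)+|b-K_\eta*b|$.

To control the tail, let $\psi$ be the probability density proportional to $e^{-4M^2s}$ on $[0,1/(4M)]$. Its characteristic function is $\hat\psi(x)=(1+O(e^{-M}))\,4M^2/(4M^2-ix)$. Hence $\varphi(\xi)=1-\prod_m(1-\hat\psi(\xi-\xi_m))$ is bounded, and it is $O(M^3/|\xi|)$ for $|\xi|\ge2q$. It equals $1$ at the $\xi_m$ and has spectrum in $[0,1/4]$.

Write $f1_{[0,2]}=\int G(\xi)e^{i\xi t}d\xi$ and set $W_\eta=m_\eta\varphi G$. The representation of $f$ and the last two bounds are immediate. For dyadic $s$ let $\gamma_s$ be the $L^2$-norm of $G$ on $\{s/2<\tau\le s\}$. By \eqref{eq:tau}, \eqref{eq:btwo} and $|b-b_2|\le|1-b_1|$,
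\[
\eta^{1/4}\|W_\eta\|_1\ls\sqrt M\Big(\eta^{1/4}+\sum_s\min\{\eta/s,s/\eta\}^{1/4}\gamma_s\Big).
\]
Since $\sum\gamma_s^2\ls1$, Young's inequality gives the first bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

Normalize $\int_{-1}^1|f|^2=1$, so that $|f|\ls M$ by Lemma \ref{lem:end}. Let $D$ be a large constant power of $(M+q)/(\delta\epsilon)$, and let $p=\log D$. Within distance $1/D$ of the endpoints we have $|f|^2/\nu\ls M^2D^{-1/2}$.

For dyadic $\eta\ge1/D$, divide the points at distance between $\eta/2$ and $\eta$ from the nearer endpoint into intervals $I$ of length $\eta/100$. Let $I^+$ be the concentric double of $I$. Multiply $f$ by a smooth bump that equals $1$ on $I$ and is supported in $I^+$. Expand the product in a Fourier series on $I^+$ and keep the $D$ lowest frequencies. By Lemma \ref{lem:end}, the resulting polynomial $f_I$ differs from $f$ on $I$ by $O(M^3D^{-1/2})$, and
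\begin{equation}\label{eq:pieces}
\sum_I\sqrt\eta\,\|f_I\|_A^2\ls M,\qquad \sum_I\eta\,\|f_I\|_2^2\ls1 .
\end{equation}

Put $\kappa=|I^+|\max_I\nu$, so that $\kappa\le1$ and $\kappa\asymp\sqrt\eta$. The sample points in $I$ can be generated by drawing $\mathrm{Bin}(N,\kappa)$ uniform points in $I^+$ and discarding some. Also $1/\nu\ls\sqrt\eta$ on $I$. The contraction principle for signs and Proposition \ref{prop:key} give random variables $Y_I$, not depending on $f$, with $\|Y_I\|_p\ls1$ and
\[
\Big|\sum_{t_k\in I}\varepsilon_k\frac{|f_I(t_k)|^2}{\nu(t_k)}\Big|
\le Y_I\sqrt\eta\Big(\|f_I\|_A\|f_I\|_2\sqrt{Np\sqrt\eta}+\|f_I\|_A^2\,p\Big).
\]
There are $O(p)$ intervals, so $\|\max_IY_I\|_p\ls1$. By \eqref{eq:pieces}, Cauchy--Schwarz and symmetrization,
\[
\Big\|\sup_f\big|\|f\|_N^2-1\big|\Big\|_p\ls\sqrt{Mp/N}+Mp/N+M^4D^{-1/2}.
\]
Markov's inequality finishes the proof. \qed

\subsection{Descriptions}\label{sec:desc}

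To prove Proposition \ref{prop:key} we show that little information is needed to locate the large values of a polynomial. We first make this notion precise.

A \emph{sender}, who sees all random data, transmits messages. The earlier messages determine a probability measure for the next one, its \emph{prior}. The sender draws the message from any law whose density with respect to the prior is at most $e^u$, and pays the \emph{cost} $u$. An object is \emph{known} if the messages determine it. All choices below can be made measurably.

Thus an element of a known finite set $S$ costs $\log|S|$. A uniform point of a subset $S$ of a known set $Z$ costs $\log(|Z|/|S|)$. A draw from the prior is free. Conditioning a block of messages on an event of probability $\gs1$ adds $O(1)$ to its cost, so bounds in expectation can be made to hold surely, up to a constant factor. We do not list the bits that give dyadic parameters or announce the next step, when other costs dominate them.

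In Lemma \ref{lem:count} only, the sender may also \emph{reveal} a sample point. It is chosen uniformly from at least $n$ unrevealed ones in a known set $Z$, and costs $\log(N|Z|/n)$.

Weight the underlying probability measure by $e^{-\mathrm{cost}}$. The result is dominated by the measure under which messages follow their priors, revealed points are uniform in $Z$, and the other sample points are independent of both. Jensen's inequality then gives, for every known function $H\ge0$,
\begin{equation}\label{eq:change}
\E\sum_{x_k\text{ unrevealed}}H(x_k)\le\E\Big[\mathrm{cost}+N\int(e^H-1)\Big].
\end{equation}
In the same way, if no point is revealed, the expected cost bounds the mutual information between the messages and the signs, given the sample.

In a \emph{timed} description each message has a dyadic time $\theta\ge1$, and its prior depends only on messages of time at most $\theta$. The \emph{weight} is the sum of $\mathrm{cost}/\theta$ over all messages. The facts above apply to the messages up to any given time. If these cost $\mathrm{cost}_\theta$ in total, then $\sum_\theta\mathrm{cost}_\theta/\theta\le2\,\mathrm{weight}$.

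We use two ways of describing a function.

\emph{Sampling} (Maurey's method). Suppose that $\|h\|_A\le1$, and that $\hat h$ is supported in a known set $\Gamma'$ with $|\hat h|\le e^u/|\Gamma'|$, $u\ge1$. Split $\hat h$ into four nonnegative parts and average $n$ random terms. At cost $O(nu)$ we get $g$ with $\|g\|_A\le2$ and $\P(|g(x)-h(x)|>\la)\le4e^{-cn\la^2}$ for each $x$.

\emph{Correcting.} Let an unknown array $c^*\ge0$ with $\|c^*\|_1\le1$ lie in a known compact convex set of such arrays. The \emph{guess} is the minimizer of a strictly convex potential $\Theta\ge0$ on this set. Suppose that a known linear functional differs by $\la$ at $c^*$ and at the guess. Then $O(1)$ bits specify a half-space that contains $c^*$ and forces the guessed value to move by $\la/2$. We intersect the convex set with it and call this a \emph{correction}.

The potential of the guess never exceeds $\Theta(c^*)$. Between a guess $c$ and a later guess $c'$ it grows at least by the Bregman distance $\Theta(c')-\Theta(c)-\langle\nabla\Theta(c),c'-c\rangle$. For $\Theta_u(c)=\sum c_i^{1+1/u}$ and any index set $S$, Cauchy--Schwarz and H\"older bound this distance from below by a constant times
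\begin{equation}\label{eq:breg}
\|c'-c\|_{\ell^1(S)}^2\big/\big(u|S|^{1/u}\big).
\end{equation}

The next lemma is a form of Chang's lemma on large spectra \cite{Cha}.

\begin{lemma}\label{lem:spec}
Let $Z\subset\T^d$ and $Y>0$ be known. Let $y$ be supported in $Z$, with $\|y\|_1\le1$ and $\|y\|_2^2\le Y$. At cost $O(\rho^{-2}L\log(3+Y|Z|))$ one can describe a set of size $O(Y/\rho^2)$ containing $\{a\in\Gamma:|\hat y(a)|\ge\rho\}$.
\end{lemma}

\begin{proof}
Splitting $y$ into four parts, we may assume $y\ge0$. Put $u=\log(3+Y|Z|)$, and consider densities $w\ge0$ for the normalized measure on $Z$ with $\int w\le1$ and $\int w^2\le Y|Z|$. The potential $\int w^{1+1/u}$ is at most $e$, and \eqref{eq:breg} holds without the factor $|S|^{1/u}$. Correct any coefficient at $a\in\Gamma$ that is wrong by $\rho/2$. This happens $O(u/\rho^2)$ times. Then apply Parseval's identity to the final guess.
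\end{proof}

Let $c^*$ be an array as above, with $D^{O(1)}$ indices. A \emph{test} consists of a threshold $s$, a gap $\la$, a number $j\ge1$, a set $Z$, and a function $\Phi=\phi_0+\sum c_i^*\phi_i$ with $|\phi_i|\le1$. All of these except $c^*$ must be known at a time $\theta\asymp j/\la^2$. Let $w$ be the measure of $\{x\in Z:|\Phi(x)|>s\}$.

\begin{lemma}\label{lem:count}
Suppose that some sample points are each assigned to one test, for which $x_k\in Z$ and $|\Phi(x_k)|\ge s+\la$. Let $\la_k$ be the gap of that test. Then
\[
\E\sum_k\la_k^2\ls L+\E\Big[\mathrm{weight}+\sum_{\rm tests}\la^2\big(j^{-1}+Ne^jw+Ne^{-j}|Z|\big)\Big].
\]
\end{lemma}

\begin{proof}
We treat the tests in order of time, keeping one guess for $c^*$ with potential $\Theta_L$. Let $W$ be the part of $Z$ where the guessed $|\Phi|$ exceeds $s+\la/2$. If $|W|>2w$, correct at a random point of $W$ with $|\Phi|\le s$, at cost $O(1)$. If at least $Ne^{-j}|Z|$ assigned, unrevealed points lie outside $W$, reveal one and correct there, at cost $O(j)$. Repeat while either rule applies.

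By \eqref{eq:breg}, the sum of $\la^2$ over all corrections is $O(L)$. This bounds the contribution of the revealed points and the added weight. At the end of a test $|W|\le2w$, and all but $Ne^{-j}|Z|$ of its unrevealed points lie in $W$. For each $\theta$ apply \eqref{eq:change} to $H=\max j1_W$, the maximum being over the tests of time $\theta$. Divide by $\theta$ and sum.
\end{proof}

\subsection{Analysis of sets with small doubling}

For finite $A\subset\Z^d$ let $u_A=|A|^{-1}\sum_{a\in A}e_a$, and let $E(A)$ be the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. We use the following results, with $K\ge2$. For (A1)--(A3) see \cite{TV}; (A4) is Sanders' theorem \cite[Theorem 1.1]{San}.
\begin{itemize}
\item[(A1)] If $|A+A|\le K|A|$, then $|mA-nA|\le K^{m+n}|A|$.
\item[(A2)] Every finite $X$ lies in $S+A-A$ for some $S\subset X$ with $|S|\le|X+A|/|A|$.
\item[(A3)] If $E(A)\ge|A|^3/K$, then some $A'\subset A$ has $|A'|\ge K^{-O(1)}|A|$ and $|A'+A'|\le K^{O(1)}|A'|$.
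\item[(A4)] If $|A+A|\le K|A|$, then $2A-2A$ contains a proper symmetric progression of dimension at most $J$ and size at least $e^{-J}|A|$, where $J=O(\log^72K)$.
\end{itemize}

If $\omega\in\T^d$ and $u\in\T$ are independent and uniform, the variables $a\cdot\omega-u$, $a\in\Z^d$, are uniform and pairwise independent. We write $\|\cdot\|$ for the distance to $0$ in $\T$.

\begin{lemma}\label{lem:chain}
Let $J\ge1$, $A\subset\Gamma$ and $|A+A|\le e^J|A|$. Suppose that $\|y\|_1\le1$, $\|y\|_2^2\le e^J|A|$, and $|\hat y|\ge\rho\ge e^{-J}$ on $A$. Then there is $A'\subset A$ with $|A'|\ge|A|/2$ and the following property. At cost $O(\rho^{-2}JL)$ one can describe a random set $Z$, with $|Z|\le e^{O(J)}/|A|$, that contains each point of $\{|u_{A'}|\ge\rho/8\}$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Call a difference popular if it has at least $e^{-2J}|A|/4$ representations in $A-A$. Let $A'$ consist of those $a$ for which $a-b$ is popular for at least half of the $b\in A$. By (A1), $|A'|\ge|A|/2$.

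Each $v=\sum_{i\le10}\pm a_i$ in $\mathcal V=5A'-5A'$ has at least $e^{-O(J)}|A|^{29}$ representations $v=\sum_{i\le30}s_ia_i'$ with $a_i'\in A$ and fixed signs $s_i$. To see this, write $v=\sum\pm(a_i-b_i)+\sum\pm b_i$. For $\gs|A|^{10}$ tuples $(b_i)$, all ten differences are popular and the last sum has $e^{-O(J)}|A|^9$ representations. Substitute all these representations. The result determines $(b_i)$.

\emph{A small known set of steps.} Put $t=e^{C_0J}$ with $C_0$ large, and $U=t/|A|$. If $U>10^{-3}$, take $Z=\T^d$. Otherwise draw $\omega,u,u_*,u_1,\dots,u_{29}$ uniformly, and define $u_{30}$ by $\sum s_iu_i=u_*$. Call $v\in\mathcal V$ \emph{resolved} if one of its representations has $\|a_i'\cdot\omega-u_i\|\le U$ for all $i\le29$.

Count such representations, divide by $(2U)^{29}$, and replace the $29$ normalized indicators by $1$, one at a time. By pairwise independence each replacement changes the count by at most $|A|^{29}/\sqrt t$ in $L^1$. Hence $v$ is unresolved with probability at most $e^{O(J)}/\sqrt t$. As $u_*$ is independent, with high probability at most $t^{3/4}$ unresolved $v$ satisfy $\|v\cdot\omega-u_*\|\le5U$.

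Let $\mathcal F$ be a Fej\'er kernel of order $\asymp1/U$ with $\mathcal F(0)=1$ and $\mathcal F\ge1/2$ on $[-34U,34U]$. The function with coefficients $\hat y(a)\mathcal F(a\cdot\omega-u_i)$ has $L^1$-norm at most $1$ and expected squared $L^2$-norm $e^{O(J)}$. By Lemma \ref{lem:spec}, each set $\{a\in A:\|a\cdot\omega-u_i\|\le34U\}$, $i\le30$, can be placed in a known set of size $e^{O(J)}$. The signed sum $\Sigma$ of these thirty sets has size $e^{O(J)}$. It contains all resolved $v$ with $\|v\cdot\omega-u_*\|\le5U$.

\emph{Doubling.} By (A2), $4A'-4A'\subset S+A'-A'$ with $S\subset4A'-4A'$ and $|S|\le e^{O(J)}$. By Chebyshev's inequality, the following holds with high probability. For each $\sigma_0\in S$ and each integer $|i|\le4$, the set $\sigma_0+A'-A'$ has a resolved element $\sigma$ with $\|\sigma\cdot\omega-u_*-iU\|\le U$.

Put $p_l=u_*+2^lu$. We construct $v_l\in2A'-2A'$ with $\|v_l\cdot\omega-p_l\|\le2U$. With high probability $v_0$ exists, and it costs $O(L)$. Given $v_l$, take $\sigma_0$ with $2v_l\in\sigma_0+A'-A'$. Since $p_{l+1}=2p_l-u_*$, one of the nine elements $\sigma$ above makes $v_{l+1}=2v_l-\sigma$ admissible. This step costs $O(J)$, because $\sigma\in\Sigma$.

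\emph{The set $Z$.} Send some $a_0\in A'$ and put $w_l=a_0\cdot\omega+p_l+u_*$. All but $t^{3/4}$ elements of $A_l=\{a\in A':\|a\cdot\omega-w_l\|\le U\}$ lie in the known set $a_0+v_l+\Sigma$. The polynomial $(2U|A'|)^{-1}\sum_{a\in A_l}e_a(x)$ has mean $u_{A'}(x)$ and variance at most $1/t$. Put $\la=\rho/8$. Sampling gives, at cost $O(\rho^{-2}J)$, a polynomial $g_l$ with frequencies in $A_l$ and $\|g_l\|_A\ls1$, such that $|g_l(x)-u_{A'}(x)|\le\la/100$ with probability close to $1$.

Do this for $l\le C L$. Let $Z$ consist of the $x$ for which $90\%$ of the values $g_l(x)$ lie within $\la/100$ of one number of modulus at least $\la$. By Markov's inequality, $Z$ has the required covering property.

Let $1\le n\le c\la/U$. Then $g_l(x+n\omega)$ is within $\la/100$ of $e^{2\pi inw_l}g_l(x)$. If both $x$ and $x+n\omega$ lie in $Z$, comparison of consecutive indices gives $\|2^lnu\|<1/4$ for $59\%$ of the $l$. These events have probability $1/2$ and are independent, since each says that two adjacent binary digits of $nu$ agree. There are at most $D$ values of $n$, so with high probability this happens for none. Then the translates $Z+n\omega$ are disjoint, and $|Z|\ls U/\la$. If one of the likely events above fails, take $Z=\emptyset$.
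\end{proof}

Call a nonnegative measure $\mu$ on $\Gamma$ \emph{$J$-structured} if $\mu\le\sum_A\alpha_A1_A/|A|$, where $\sum\alpha_A\le1$, $|A|\ge e^{-J}M$ and $|A+A|\le e^J|A|$.

\begin{lemma}\label{lem:cover}
Let $\mu$ be $J$-structured, $\|y\|_1\le1$, $\|y\|_\infty\le e^JM$ and $\rho\ge e^{-J}$. Suppose that $\alpha=\mu\{|\hat y|\ge\rho\}\ge e^{-J}$. At cost $O(\rho^{-2}JL)$ one can describe a set $\Gamma'$ with $|\Gamma'|\le e^{O(J)}M$ and $\mu(\Gamma')\ge\alpha/2$.
\end{lemma}

\begin{proof}
We enlarge a known set $Z$, initially empty, as long as $|\widehat{y1_{Z^c}}|\ge\rho/2$ on a set of $\mu$-measure $\alpha/2$. That set contains a set $A$ of size at least $e^{-O(J)}M$ with $|A+A|\le e^{O(J)}|A|$.

Consider all $S\subset Z^c$, $A_1\subset A$, $y_1$ and $\rho_1$ such that
\[
\beta:=\int_S|y|\ge\Big(\frac\rho{2\rho_1}\Big)^2,\quad
\frac{|A_1|}{|A|}\ge\Big(\frac\rho{2\rho_1}\Big)^2,\quad
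|y_1|=\frac{|y|1_S}\beta,\quad |\hat y_1|\ge\rho_1\text{ on }A_1 .
\]
One choice is $S=Z^c$, $A_1=A$, $\rho_1=\rho/(2\beta)$. Take a choice with $\rho_1$ more than half of the supremum. On a quarter $A_2$ of $A_1$ the values of $\hat y_1$ lie in one quadrant. Apply Lemma \ref{lem:chain} to $A_2$ and $y_1$, and put $h=u_{A'}$. Then $\int|y_1||h|\ge\rho_1/2$.

We claim that for all $s$ above a large constant, $\{|h|\ge s\rho_1\}$ has $|y_1|$-measure less than $s^{-3/2}$. Otherwise restrict $|y_1|$ to this set, normalize it, and give it the phase of $h$. The coefficients of the new function have mean modulus at least $s\rho_1$ on $A'$. So for some $s'\ge s/2$ they exceed $s'\rho_1$ on a fraction $\gs(s/s')^2$ of $A'$. This is an admissible choice with $s'\rho_1$ in place of $\rho_1$, a contradiction.

It follows that $\{|h|\ge\rho_1/8\}$ has $|y_1|$-measure $\gs1$. Lemma \ref{lem:chain} thus adds to $Z$ a set of $|y|$-measure $\gs\beta$, at cost $O(\rho_1^{-2}JL)=O(\beta\rho^{-2}JL)$. The process ends after $O(\rho^{-2})$ steps, within the stated cost, and with $|Z|\le e^{O(J)}/M$. Now $|\widehat{y1_Z}|\ge\rho/2$ on a set of $\mu$-measure $\alpha/2$. Apply Lemma \ref{lem:spec}.
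\end{proof}

In the next lemma the data may depend on the sample.

\begin{lemma}\label{lem:top}
Let $A\subset\Gamma$, $|A|\ge M$ and $1\le j\ls L$. At cost $O(jL)$ one can describe a set $Y$ with $|Y|\ls1/M$ and
\[
\E\,\#\{k:|u_A(x_k)|\ge0.99,\ x_k\notin Y\}\ls L+\E[e^{-j}N/M].
\]
\end{lemma}

\begin{proof}
Let $B=\{|u_A|>0.98\}$, and let $m\ge1$ be the least integer with $|B|\ge e^{-m}/|A|$. If $m>4(j+L)$, put $Y'=\emptyset$.

Otherwise let $\chi$ be the phase of $u_A$ and $y=\chi1_B/|B|$. The set $A_1=\{a\in A:\operatorname{Re}\hat y(a)\ge0.96\}$ contains half of $A$. The coefficients of $\chi y$ exceed $1/2$ in modulus on $A_1+A_1$, so $|A_1+A_1|\le4e^m|A|$. By Lemma \ref{lem:cover}, at cost $O(mL)$ a set $A_2\subset A$ with $|A_2|\ge|A|/4$ lies in a known set of size $e^{O(m)}|A|$. On $B$ we have $|u_{A_2}|\ge0.92$. Sampling $O(L)$ terms of $u_{A_2}$ and thresholding gives, at cost $O(mL)$, a set $Y'$ with $|Y'|\ls1/M$ and $|B\setminus Y'|\ls e^{-4(j+L)}$.

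Apply Lemma \ref{lem:count} to $\Phi=u_A$, with threshold $0.98$ and gap $0.01$. Use the test on the complement of $Y'$, with parameter $j+L$. If $m\le4j$, put $Y=Y'$. Otherwise put $Y=\emptyset$ and add the test on $Y'$, with parameter $m/2$. In both cases the weight is $O(L)$.
\end{proof}

\subsection{Analysis of sets with small energy}

Sampling needs about $\la^{-2}$ frequencies to detect a value of size $\la$. We now show that far fewer suffice if the energy is small. The reason is that a cubic expression in a few terms predicts the remaining coefficients.

\begin{lemma}\label{lem:block}
Let $V$ be large, $t\ge V^{30}$, $|A|\le t$ and $E(A)\le V^{-30}t^3$. Suppose that $A$ lies in a known set $\Gamma'$ of size at most $e^ut$, where $u\ge\log V$. Let $G$ have frequencies in $A$ and $\|G\|_2\le1$. At cost $O(V^{-2.01}tu)$ one can describe a set $W$ with
\[
|W|\le1/200,\qquad|\{|G|\ge V\}\setminus W|\le V^{-2.3}.
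\]
\end{lemma}

\begin{proof}
Put $\sigma^2=V^{2.01}$ and $s=t/\sigma^2$. A \emph{copy} of $G$ keeps each coefficient independently with probability $p_a=\min\{1,s|\hat G(a)|^2+s/t\}$, divides it by $p_a$, and rounds it randomly to $s^{-1/2}\Z[i]$ without bias. Each coefficient has variance $O(1/s)$. With probability close to $1$ there are $O(s)$ terms, and the copy costs $O(su)$.

Take one copy $G'$ and let $\Omega_1=\{|G'|\le C\sigma\}$. By Chebyshev's inequality we can arrange that $|\Omega_1^c|\le10^{-3}$ and $\int_{\Omega_1}|G|^4\ls\sigma^2$.

Put $\beta=t^{-1}|\sum_{a\in A}e_a|^2$ and $w=\beta*(1_{\Omega_1}|G|^2)$, so that $\int w\le1$. At most $V^{-10}t$ frequencies have $\hat\beta\ge V^{-10}$. They have at least $V^{-10}t$ representations in $\Gamma'-\Gamma'$, so they lie in a known set of size $V^{10}e^{2u}t$. Sending these coefficients of $w$, rounded, costs $O(su)$ and gives $\tilde w$ with $\|w-\tilde w\|_2\le1/\sigma$. The known set $\Omega=\Omega_1\cap\{|\tilde w|\le10^4\}$ satisfies $|\Omega^c|\le1/500$ and
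\begin{equation}\label{eq:omega}
\int_\Omega|G|^2w\ls1 .
\end{equation}

For three independent copies, $H=1_\Omega G_1\overline{G_2}G_3$ has mean $F=1_\Omega|G|^2G$. Let $v(a)$ be the variance of $\hat H(a)$. Clearly $\sum_av(a)\ls\sigma^6$. We claim that
\begin{equation}\label{eq:var}
\sum_{a\in A'}v(a)\ls\sigma^3\qquad\text{whenever }|A'|\le t .
\end{equation}
Expand $H$ in the three independent errors. A term with one error contains a factor $\psi$ of modulus $1_\Omega|G|^2$. Let $\beta'$ be defined from $A'$ as $\beta$ was from $A$. The term contributes at most a constant times
\[
\frac1s\sum_{a\in A',b\in A}|\hat\psi(a\pm b)|^2
\le\sigma^2\iint|\psi(x)\psi(x')|\sqrt{\beta\beta'}(x-x')
\le\sigma^2\Big(\int_\Omega|G|^2w\Big)^{1/2}\|\psi\|_2 .
\]
This is $O(\sigma^3)$ by \eqref{eq:omega}. For the other terms we use $\|1_{A'}*1_{\pm A}*1_{\pm A}\|_\infty\le\sqrt{tE(A)}\le V^{-15}t^2$ and Parseval's identity. Terms with two and three errors contribute $O(\sigma^4V^{-15})$ and $O(\sigma^6V^{-15})$. This proves \eqref{eq:var}.

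Let $m(a)$ be the median of $31$ independent versions of $\hat H(a)$, taken separately for real and imaginary parts. Then $\E|m(a)-\hat F(a)|^p\ls v(a)^{p/2}$ for $2\le p\le30$. Use $p=2$ on the $t$ frequencies of largest variance. Elsewhere $v(a)\ls\sigma^3/t$, and we use $p=30$ and H\"older's inequality. With probability close to $1$,
\begin{equation}\label{eq:median}
\|m-\hat F\|_{\ell^2(A'')}\le C\sigma^{1.6}\qquad\text{for all sets with }|A''|\le2t .
\end{equation}

The messages determine a polynomial $\tilde G$ with at most $t$ terms and $\|\tilde G\|_2\le1$ for which $1_\Omega|\tilde G|^2\tilde G$ satisfies \eqref{eq:median} in place of $F$. One exists, since $G$ qualifies. From $\operatorname{Re}(|z|^2z-|z'|^2z')\overline{(z-z')}\ge|z-z'|^4/4$ we get $\int_\Omega|G-\tilde G|^4\ls\sigma^{1.6}$. Take $W=\Omega^c\cup\{|\tilde G|\ge V/2\}$.
\end{proof}

For the rest of this subsection $K$ is large, $M\le D^{O(1)}$, and
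\begin{equation}\label{eq:low}
A\subset\Gamma,\quad |A|\le M,\quad E(A)\le M^3/K,\quad \operatorname{supp}\hat h\subset A,\quad\|h\|_2^2\le1/M .
\end{equation}
For dyadic $\la\le1$ we write $\ell=\la^{-2}$ and $B=\{|h|\ge\la\}$. Then $|B|\le\ell/M$.

\begin{lemma}\label{lem:sketch}
Suppose that $K^{1/4}\le\ell\le M/\sqrt K$. Let $A$ lie in a known set $\Gamma'$ of size at most $e^uM$, let $Z_0$ be known, and let $u,n\ge\log K$. At cost $K^{-c}\ell un$ one can describe a set $Z$ with
\[
|Z|\le\sqrt K\,\ell/M+e^{-n}|Z_0|,\qquad|(B\cap Z_0)\setminus Z|\le K^{-c}\ell/M .
\]
\end{lemma}

\begin{proof}
We use random frequency windows, as in sparse Fourier algorithms. Put $V=K^{1/1000}$, $T=V^{1/1000}$, $t=V^2\ell$ and $(2U)^3=t/M$. Draw $\omega_i,u_i$ uniformly for $i=1,2,3$. Let $A_0$ consist of the $a\in A$ with $\|a\cdot\omega_i-u_i\|\le U$ for all $i$, and put $g=(M/t)\sum_{a\in A_0}\hat h(a)e_a$.

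First we show that $\E E(A_0)\ls t^3/K+t^2$. Consider a quadruple $a,a+v,a+v',a+v+v'$. If $v,v'$ are linearly independent, it survives with probability $O(U^9)$. Suppose that $v=pv_0$ and $v'=p'v_0$ with coprime non-zero $p,p'$ and $v_0\neq0$. Then the probability is $O(U^9+U^6\max\{|p|,|p'|\}^{-3})$, and the last factor is summable over $(p,p')$. Quadruples with $v=0$ or $v'=0$ contribute $O(t^2)$.

With probability $1-O(1/T)$, none of $|A_0|$, $E(A_0)$, $\|g\|_2^2$ and the size of the window in $\Gamma'$ exceeds $T$ times its mean. In this case apply Lemma \ref{lem:block} to $\sqrt{t/T}\,g$, with parameters $Tt$ and $V/(4\sqrt T)$. At cost $O(V^{-0.007}\ell u)$ it gives $W_0$ with $|W_0|\le1/200$, such that $Y=\{|g|\ge\la/4\}\setminus W_0$ has measure at most $V^{-2.2}$. Otherwise put $W_0=\emptyset$.

Consider the $Q\asymp M/t$ shifts $z=\sum n_i\omega_i$ with $|n_i|\le1/(20U)$. The difference of any two is uniform in $\T^d$. Let $W$ be the set of $x$ such that $x+z\in W_0$ for at least half of the shifts.

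For $x\in B$, the variable $e^{-2\pi i\sum n_iu_i}g(x+z)$ has a mean of modulus at least $\la/2$ and variance at most $1/t$. So $\P(|g(x+z)|<\la/4)\ls V^{-2}$. Moreover, the $x\in B$ with a quarter of their shifts in $Y$ have measure at most
\[
\frac4Q\Big(|Y|+\sum_{z\ne z'}|(B+z)\cap(B+z')|\Big).
\]
The sum has mean at most $Q^2|B|^2\ls V^{-4}$. Altogether $\E|B\setminus W|\ls\ell/(TM)$.

Next let $X=\{x:\P(x\in W)\ge1/4\}$. By Cauchy--Schwarz,
\[
\frac{|X|}8\le\E\int_{W_0}\frac1Q\sum_z1_{X+z}\le\frac1{\sqrt{200}}\Big(\frac{|X|}Q+|X|^2\Big)^{1/2}.
\]
This forces $|X|\le1/Q$. Take $Cn$ independent versions of $W$, and let $Z$ be the set of points of $Z_0$ that lie in more than half of them. Hoeffding's inequality gives the claim.
\end{proof}

The number of repetitions $n$ must be of order $L$ if $Z_0=\T^d$. The next lemma avoids this loss.

\begin{lemma}\label{lem:glue}
Let $R$ be large, $J\ge\log R$ and $\ell\le e^{4J}$. Suppose that $A$ is a disjoint union of pieces $A_b$ of size at least $e^{-J}M$. Suppose that each piece lies in a translate of a proper symmetric progression $P\subset2\Gamma-2\Gamma$ of dimension at most $J$ and size at most $e^JM$.

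At cost $J^{O(1)}(R^8+\ell/R)L$ one can describe sets $\Gamma'$ and $Z$, with $|\Gamma'|\le e^{O(J^2)}M$ and $|Z|\le e^{O(J^2)}/M$, such that the part $h_0$ of $h$ outside $\Gamma'$ satisfies $|\{|h_0|\ge\la\}\setminus Z|\le1/M$.
\end{lemma}

\begin{proof}
Each progression costs $O(JL)$. Put $\kappa=e^{-3J}$ and
\[
\mathcal B_P=\{z:|1-e_p(z)|\le\kappa\text{ for all }p\in P\}.
\]
The pigeonhole bound for Bohr sets and Parseval's identity give $|\mathcal B_P|\ge e^{-O(J^2)}/M$ and $|\mathcal B_P+\mathcal B_P|\le4/|P|$. Let $J_1=CJ^2$ with $C$ large.

Call $y$ \emph{local} if it is supported in a translate of some $\mathcal B_P$, with $\|y\|_1\le1$ and $\|y\|_\infty\le e^{J_1}M$. A random point of this translate places the support in a known translate of $\mathcal B_P+\mathcal B_P$. Start with $\Gamma'=\emptyset$. If a local $y$ has $|\hat y|\ge R^{-2}$ on $R^{-4}M$ elements of $A\setminus\Gamma'$, cover them by Lemma \ref{lem:spec}. After at most $R^4$ steps,
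\begin{equation}\label{eq:local}
\frac1M\sum_{a\in A\setminus\Gamma'}|\hat y(a)|^2\le2R^{-4}\qquad\text{for all local }y .
\end{equation}

Call $v$ \emph{simple} if its frequencies lie in $\Gamma$ and in a translate of some $P$, with $\|v\|_A\le1$ and $\|v\|_2^2\le e^{2J_1}/M$. Start with $Z=\emptyset$ and put $B'=\{|h_0|\ge\la\}\setminus Z$. We claim that if $|B'|>1/M$, then some simple $v$ has mean square at least $R\la^2$ on $B'$.

Granting this, for some dyadic $\tau\ge\la$ the set $\{|v|\ge\tau\}$ contains a fraction $\beta\gs R\la^2/(J\tau^2)$ of $B'$. Discard the coefficients of $v$ above $e^{3J_1}/M$, whose sum is negligible, and sample $O(\tau^{-2}L)$ terms. At cost $J^{O(1)}\beta\ell L/R$ we get a set of measure $e^{O(J^2)}/M$ containing a fraction $\beta/2$ of $B'$. Add it to $Z$ and repeat. The numbers $\beta$ sum to $O(J)$, which proves the lemma.

Suppose that the claim fails. The restrictions of $h_0$ to the pieces are multiples $\gamma_bv_b$ of simple functions, where $\sum\gamma_b\le1$ and $\|v_b\|_2^2=1/|A_b|$. Some $|v_b|$ has mean at least $\la$ on $B'$. By the Paley--Zygmund inequality, $B''=B'\cap\{|v_b|\ge\la/2\}$ has measure at least $|B'|/(4R)$. Let $P$ belong to this piece. Since $|v_b|\ge\la/4$ on $B''+\mathcal B_P$, this set has measure at most $e^{O(J)}/M$.

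Let $x$ be the sum of independent uniform points of $B''$ and $\mathcal B_P$. With probability at least $1/2$, the set $S=B''\cap(x+\mathcal B_P)$ has measure at least $e^{-J_1}/M$. In that case let $y$ be the phase of $h_0$ times $1_S/|S|$. This function is local.

Let $V_s$ be the part of $h_0$ with frequencies in $s+P$, and $n_s=|(A\setminus\Gamma')\cap(s+P)|$. Then $h_0=|P|^{-1}\sum_sV_s$, and $V_s\bar e_s$ is almost constant on $S$. Hence
\[
\la-\kappa\le\frac1{|P|}\sum_s|V_s(x)||\hat y(s)| .
\]
By Cauchy--Schwarz and Parseval, the terms with $n_s<e^{-2J_1}M$ contribute at most $(e^{-J_1}M/|P|)^{1/2}\le\la/4$. For the other terms we use \eqref{eq:local} and $|\hat y(a-p)|\le|\hat y(a)|+\kappa$, $p\in P$. Cauchy--Schwarz gives
\[
\Xi(x):=\frac1{|P|}\sum_{n_s\ge e^{-2J_1}M}\frac M{n_s}|V_s(x)|^2\gs R^4\la^2 .
\]
But $\Xi=\sum\pi_s|v_s|^2$, where $v_s=V_s/(\sqrt{n_s}\|V_s\|_2)$ is simple and the weights $\pi_s=M\|V_s\|_2^2/|P|$ have sum at most $1$. Each $v_s$ has mean square at most $4R^2\la^2$ on $B''$, and $|v_s|$ changes by at most $\kappa$ under shifts in $\mathcal B_P$. So $\E\Xi(x)\ls R^2\la^2$, a contradiction.
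\end{proof}

\begin{lemma}\label{lem:capture}
There is an absolute $\gamma>0$ such that, under \eqref{eq:low}, one can describe at cost $K^{-\gamma}\ell L$ a set $Z$ with
\[
|Z|\le K\ell/M,\qquad|B\setminus Z|\le K^{-\gamma}\ell/M .
\]
For $\ell\le K^{1/4}$ one may take $Z=\emptyset$.
\end{lemma}

\begin{proof}
Splitting the coefficients of $h$ at the size $K^{1/6}/M$ gives $\|h\|_4^4\ls K^{-1/3}/M$. This settles the case $\ell\le K^{1/4}$. If $K\ell\ge M$, take $Z=\T^d$. In particular the lemma holds for $K\ge M$, so we may assume it for $K^2$.

Let $J=\log^CK$. Using (A3), (A4), (A1) and the pigeonhole principle, remove from $A$ pieces as in Lemma \ref{lem:glue}, until the rest has energy at most $M^3/K^2$. Let $h_2$ be the part of $h$ on the rest.

To the part on the pieces apply Lemma \ref{lem:glue} at height $\la/4$, with $R=K^{1/100}$. If $16\ell>e^{4J}$, instead describe all the translated progressions and let $\Gamma'$ be their union. In either case $h=h_0+h_1+h_2$, where $h_1$ has frequencies in a known set of size $e^{O(J^2)}M$, and $\{|h_0|\ge\la/4\}$ is covered up to measure $1/M$.

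Cover $\{|h_1|\ge\la/4\}$ by Lemma \ref{lem:sketch} with $Z_0=\T^d$, $u=O(J^2)$ and $n=O(L)$. Cover $\{|h_2|\ge\la/2\}$ by the induction hypothesis. The union $Z_0$ of the three sets has measure at most $e^{O(J^2)}\ell/M$. Finally apply Lemma \ref{lem:sketch} to $h$ and this $Z_0$, with $u=O(L)$ and $n=O(J^2)$.

The total cost divided by $\ell L$, and the missed measure divided by $\ell/M$, are at most $4K^{-2\gamma}+J^{O(1)}K^{-c}$. This is less than $K^{-\gamma}$ for $\gamma=c/2$ and large $K$.
\end{proof}

\subsection{Approximation at all amplitudes}

Let $\K_M$ be the set of polynomials with nonnegative coefficients on $\Gamma$, $\|f\|_A\le1$ and $\|f\|_2^2\le1/M$.

\begin{proposition}\label{prop:approx}
Let the sender choose an integer $M\le D$, a polynomial $f\in\K_M$, and a dyadic $j_0$ above a large constant. There is a description of weight $O(L)$ such that, for each dyadic $\la\le1$, a polynomial $F_\la\in\K_M$ is known at time $O(j_0/\la^2)$, and
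\begin{equation}\label{eq:approx}
\E\Big[\sum_k\la^*(x_k)^2-e^{-j_0}\frac NM\Big]\ls L .
\end{equation}
Here $\la^*(x)$ is the largest $\la$ with $|f(x)-F_\la(x)|>\la$, or $0$ if there is none.
\end{proposition}

\begin{proof}
We construct the description in Steps 1 and 2. We also allow the sender to abstain, in which case the bracket in \eqref{eq:approx} counts as $0$. For fixed $N$ and $\Gamma$, let $\Psi\in[0,N]$ be the supremum of the left side of \eqref{eq:approx} over all randomized ways of choosing $(M,f,j_0)$. We will show that $\Psi\le\Psi/2+O(L)$.

Three large constants occur. They are chosen in the order $C_1$, $n$, $C_2$, and the lower bound on $j_0$ is chosen last. Put $j_r=2^rj_0$, and let $r^*$ be the least $r\ge0$ with $j_r\ge10L$. Put $\la_{r,\theta}=\sqrt{j_r/\theta}$.

\medskip\emph{Step 1: decomposition by energy.}
We construct $f=\sum_{r\le r^*}f^r$, with nonnegative coefficients, such that $f^{>r}=\sum_{r'>r}f^{r'}$ satisfies
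\begin{equation}\label{eq:energy}
\|f^{>r}\|_4^4\le e^{-C_1j_r}/M .
\end{equation}

Fix $r<r^*$, write $j=j_r$, and start from $f^{>r-1}$, which is $f$ for $r=0$. Suppose that the current polynomial has $\|\cdot\|_4^4>e^{-2C_1j}/M$. Its coefficients outside a range $[e^{-Cj}/M,e^{Cj}/M]$ contribute negligibly to this norm. So by (A3) it dominates, coefficientwise, an \emph{atom} $\alpha_Au_A$ with
\[
\alpha_A\ge e^{-O(j)},\qquad e^{-O(j)}M\le|A|\le e^{O(j)}M,\qquad|A+A|\le e^{O(j)}|A| .
\]
Subtract atoms until the norm bound fails. Let $\mu$ be the coefficient vector of their sum, and $\alpha_r$ its mass.

We build increasing sets $\Gamma_{r,\theta}$, known at time $\theta$. Let $h$ be the polynomial formed by the part of $\mu$ outside the current set. Suppose that at time $\theta$ the set $\{|h|>\la_{r,\theta}\}$ has measure above $e^{-C_2j}/M$. Let $y$ be the phase of $h$ on this set, normalized in $L^1$. For some dyadic $\rho\ge\la_{r,\theta}/4$, the uncovered mass $\alpha$ of $\{|\hat y|\ge\rho\}$ is $\gs(\la_{r,\theta}/\rho)^2$. Lemma \ref{lem:cover}, with $J=O(j)$, covers half of this mass at cost $O(\alpha\theta L)$. Repeat as long as possible.

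We stop at a time $\theta_r=e^{O(j)}$, with a final set $\Gamma_r$ of size $e^{O(j)}M$. By then $\|h\|_4^4\le(\la_{r,\theta_r}^2+e^{-C_2j})/M$. An uncovered mass of $e^{-C_1j}$ would contain that fraction of some atom, and would give $\|h\|_4^4\ge e^{-O(j)}/M$. So, if $\theta_r$ and $C_2$ are large enough, the uncovered mass is less than $e^{-C_1j}$.

Let $f^r$ be the part of $\mu$ on $\Gamma_r$. Then \eqref{eq:energy} holds and $\sum_r\alpha_r\le2$. The total weight is $O(L)$, because each unit of mass is covered only once. Finally let $f^{r^*}$ be what remains, with $\Gamma_{r^*,\theta}=\Gamma_{r^*}=\Gamma$ and $\theta_{r^*}=1$.

Let $v_{r,\theta}$ be the part of $f^r$ outside $\Gamma_{r,\theta}$. It vanishes for $\theta\ge\theta_r$, and
\begin{equation}\label{eq:unc}
|\{|v_{r,\theta}|>2\la_{r,\theta}\}|\le2e^{-C_2j_r}/M .
\end{equation}
Define
\[
R_r=\max_\theta|v_{r,\theta}|1_{\{|v_{r,\theta}|>8\la_{r,\theta}\}},\qquad R=\sum_rR_r .
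\]
By \eqref{eq:unc}, $\|R\|_2^2\ls1/M$.

\medskip\emph{Step 2: corrections.}
We keep one guess $(g^r)$ for $(f^r)$, with nonnegative coefficients. It is constrained by $\sum g^r\in\K_M$ and by \eqref{eq:energy}. From time $\theta_r$ on, the frequencies of $g^r$ must lie in $\Gamma_r$. The potential is
\[
\sum_r\Theta_L(\hat g^r)+\sum_{r<r^*}M^{1/j_r}\Theta_{j_r}(\hat g^r)
+\sum_{r<r^*}e^{-j_r}\Big(\sqrt M\,\Theta_2(\hat g^{>r})+M\|g^{>r}\|_2^2\Big).
\]
Its value at $(f^r)$ is $O(1)$.

For $r<r^*$ put $M_r=2e^{20j_r}M$ and $K_r=e^{C_1j_r/2}$. Call a set $B$ \emph{$r$-thin} if
\[
|B\cap\{|h|\ge1\}|\le e^{-10j_r}\|h\|_2^2
\]
for all $h$ whose frequency set has size at most $M_r$ and energy at most $M_r^3/K_r$. At time $\theta$ we apply the following two rules, with $\la=\la_{r,\theta}$, until neither applies for any $r$.

(i) Suppose that the part of $f^r-g^r$ on $\Gamma_{r,\theta}$ exceeds $\la$ in modulus on a set of measure above $e^{-10j_{r^*}}/M$. Correct at a random point of this set. This costs $O(L+j_r)$. By \eqref{eq:breg} it raises the potential by $\gs\la^2/\min\{j_r,L\}$.

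(ii) Suppose that $B=\{|f^{>r}-g^{>r}|>\la\}$ is not $r$-thin, with witness $h$. Apply Lemma \ref{lem:capture} to a multiple of $h$, with parameters $M_r$, $K_r$ and $\ell\asymp M_r\|h\|_2^2$. For large $C_1$, the resulting set $Z$ meets $B$ in a set $S$ of measure $\gs e^{-10j_r}\ell/M_r$.

Correct at random points of $Z$ where the error exceeds $\la/2$, as long as these have measure at least $|S|/2$. Each correction costs $O(j_r)$ and raises the potential by $\gs\la^2/L$. At the end, $g^{>r}$ has moved by $\la/2$ on half of $S$. So the potential has also risen by $\gs e^{-31j_r}\la^2\ell$. For large $C_1$, the cost $K_r^{-\gamma}\ell L$ of $Z$ is at most $\theta L$ times this amount.

Under both rules the cost is $O(\theta L)$ times the gain in potential. Hence the weight is $O(L)$. Let $g_\theta$ be the guess at the end of time $\theta$. For $\theta=2^{30}j_r/\la^2$ define
\[
F_{\la,r}=g_\theta^{>r}+\sum_{r'\le r}g_\theta^{r'}\big|_{\Gamma_{r',\theta}},\qquad
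f_{\la,r}=f-\sum_{r'\le r}v_{r',\theta},\qquad F_\la=F_{\la,0}.
\]

\medskip\emph{Step 3: the measure of the errors.}
Let $B_{r,\theta}=\{|f^{>r}-g_\theta^{>r}|>\la_{r,\theta}\}$, which is $r$-thin. Put $w_r=M\sum_\theta\la_{r,\theta}^2|B_{r,\theta}|$. We claim that $w_r\ls e^{-5j_r}$.

Fix $r<r^*$. Put $\theta'=128\theta$, so that $\la_{r+1,\theta'}=\la_{r,\theta}/8$. Let $c$ be the coefficient vector of $g_\theta^{>r}$, and $c'$ that of $g_{\theta'}^{>r+1}+g_{\theta'}^{r+1}|_{\Gamma_{r+1,\theta'}}$. Let $h$ have the coefficients $c'-c$. Then $|h|\ge\la_{r,\theta}/2$ on $B_{r,\theta}$, except on $B_{r+1,\theta'}$ and on the small sets of rule (i) and \eqref{eq:unc}. Define
\[
\sigma_\theta=\sum_a(c'_a-c_a)^2\big(1+(M(c_a+c_a'))^{-1/2}\big).
\]
Always $\sigma_\theta\ls1/M$. If $\theta'\ge\theta_{r+1}$, then $c'$ is the coefficient vector of $g_{\theta'}^{>r}$, and the potential rises by $\gs e^{-j_r}M\sigma_\theta$ between $\theta$ and $\theta'$. Only $O(j_r)$ times are earlier. Hence $\sum_\theta\sigma_\theta\ls e^{j_r}/M$.

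The set $\{c+c'>e^{-20j_r}/M\}$ has size at most $M_r$. By the constraint \eqref{eq:energy}, its energy is at most $M_r^3/K_r$. So thinness applies to the part of $h$ on this set. The rest of $h$ has squared norm at most $e^{-10j_r}\sigma_\theta$. Therefore
\[
\la_{r,\theta}^2\,|B_{r,\theta}\cap\{|h|\ge\la_{r,\theta}/2\}|\ls e^{-10j_r}\sigma_\theta .
\]
Summing over $\theta$ gives $w_r\le64w_{r+1}+e^{-5j_r}$. Since $w_{r^*}=0$, the claim follows.

Together with rule (i), this shows that the sets $E_{\la,r}=\{|f_{\la,r}-F_{\la,r}|>\la/100\}$ satisfy the first bound below. The second follows from the definition of $R$.
\begin{equation}\label{eq:err}
\sum_\la\la^2|E_{\la,r}|\ls e^{-5j_r}/M,\qquad|f-f_{\la,r}|\le R+\la/100 .
\end{equation}

\medskip\emph{Step 4: the errors on the sample.}
Put $Z_{\la,r}=\{|F_{\la,r}-F_\la|\ge\la/4\}$ for $r\le r^*$, and $Z_{\la,r^*+1}=\T^d$. For $r\le r^*$ this set lies in $E_{\la,r}\cup E_{\la,0}\cup\{R\ge\la/10\}$. Hence $\sum_\la\la^2|Z_{\la,r}|\ls1/M$.

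Consider a sample point with $\la^*=\la>0$ and $R\le\la/100$. Since $Z_{\la,0}=\emptyset$, it lies in $Z_{\la,r+1}\setminus Z_{\la,r}$ for some $r$. We assign it to the test on this set with $\Phi=f_{\la,r}-F_\la$, threshold $\la/3$, gap $\la/2$ and $j=2j_r$. The array is indexed by $r$, the time of covering, and the frequency. By \eqref{eq:err}, $|\Phi|\ge0.98\la$ at the point, while $|\Phi|\le0.26\la$ outside $Z_{\la,r}\cup E_{\la,r}$. Lemma \ref{lem:count} and $j_{r^*}\ge10L$ give
\begin{equation}\label{eq:step4}
\E\sum_k\la^*(x_k)^2\le10^4\,\E\sum_kR(x_k)^2+O\big(L+\E[e^{-1.5j_0}N/M]\big).
\end{equation}

\medskip\emph{Step 5: amplification.}
It remains to bound $R$ on the sample. We dominate it by $n^{-1/2}$ times other polynomials, to which the definition of $\Psi$ applies. The random shift used for this comes from Croot and Sisask \cite{CS}. We take $n$ to be a power of $4$.

We have $R^2\le2\sum_r\alpha_r\tilde R_r^2$, where $\tilde R_r=R_r/\alpha_r$. Let the sender choose $r$ with probability $\alpha_r/2$ and abstain otherwise. We must bound $\E\sum_k\tilde R_r(x_k)^2$. Write $j=j_r$.

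Label each frequency by the time at which it enters $\Gamma_{r,\theta}$, or by $\infty$. There are $O(j)$ labels. We have $v_{r,\theta}=\sum_A\alpha_Ah_{A,\theta}$, where $h_{A,\theta}$ is the average of $\chi_\theta(b)e_b$ over $b\in A$, and $\chi_\theta\in\{0,1\}$ depends only on the label.

Fix an atom, and draw $b,b_1,\dots,b_n$ independently and uniformly from $A$. Let $\zeta$ list the differences $b_i-b$ and the labels of the $b_i$. Given $\zeta$, the element $b$ is uniform on a set $A_\zeta\subset A$. Thus
\[
h_{A,\theta}(x)=\E_\zeta\Big[u_{A_\zeta}(x)\,\frac1n\sum_i\chi_\theta(b_i)e_{b_i-b}(x)\Big].
\]
The second factor has $L^4$-norm at most $|h_{A,\theta}(x)|+O(n^{-1/2})$. By H\"older's inequality,
\[
|h_{A,\theta}(x)|\le\big(|h_{A,\theta}(x)|+O(n^{-1/2})\big)\|u_{A_\zeta}(x)\|_{4/3}.
\]
If the last norm is at most $0.999$, we can solve for $|h_{A,\theta}(x)|$. Otherwise $|u_{A_\zeta}(x)|\ge0.99$ with probability at least $1/2$. So put $\varphi=1$ where $|u_{A_\zeta}|\ge0.99$, and $\varphi=n^{-1/2}|u_{A_\zeta}|$ elsewhere. Choosing also the atom at random, with probabilities $\alpha_A/\alpha_r$, we obtain
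\begin{equation}\label{eq:amp}
\tilde R_r(x)\le C_3\|\varphi(x)\|_{4/3},
\end{equation}
where $C_3$ does not depend on $n$ or $C_2$.

By (A1), $\zeta$ takes at most $e^{O(nj)}|A|^n$ values, and each has probability $|A_\zeta|/|A|^{n+1}$. The non-zero values of $\tilde R_r$ are at least $e^{-O(j)}$. So there is a positive integer $M'\ge e^{-O(nj)}M$ such that \eqref{eq:amp} stays true, with $2C_3$, if we put $\varphi=0$ and abstain whenever $|A_\zeta|<M'$. Choose a dyadic $j'\asymp nj$ with $e^{-j'}/M'\le e^{-10j}/M$. Finally choose $C_2$ so that $C_2j\ge j'+10j$.

\medskip\emph{Step 6: closing the estimate.}
Apply Steps 1 and 2 to $(M',u_{A_\zeta},j')$, obtaining polynomials $F'_\la$. For dyadic $\tau<n^{-1/2}$ put $Y_\tau=\{|F'_\la|\ge\la\}$ with $\la=\sqrt n\,\tau/2$. Let $Y_1$ be the set of Lemma \ref{lem:top} for $(A_\zeta,M',j')$. The other $Y_\tau$ are empty. Then
\begin{equation}\label{eq:Y}
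|Y_\tau|\ls\frac1{M'\tau^2},\qquad\sum_\tau\tau^2\,\mathrm{cost}(Y_\tau)\ls j'L .
\end{equation}
Write $\varphi=\varphi_0+\varphi_1$, where $\varphi_1$ is the restriction to the points that satisfy $\tau\le\varphi(x)<2\tau$ and $x\in Y_\tau$ for some $\tau$. Where $0<\varphi_0<1$, it is at most $4n^{-1/2}$ times the function $\la^*$ of $u_{A_\zeta}$. The definition of $\Psi$ and Lemma \ref{lem:top} give
\begin{equation}\label{eq:phi0}
\E\sum_k\varphi_0(x_k)^2\le16\Psi/n+O\big(L+\E[e^{-10j}N/M]\big).
\end{equation}
With \eqref{eq:amp}, this bounds the contribution of the sample points at which $\|\varphi_0\|_{4/3}\ge\|\varphi_1\|_{4/3}$.

At any other point with $\la\le\tilde R_r(x)<2\la$ we have $\|\varphi_1(x)\|_{4/3}\gs\la$. For a small dyadic constant $c$ this implies
\[
\sum_{s=1,2,4,\dots}s^{4/3}\,\P(x\in Y_{cs\la})\gs1 .
\]
Let $Z_\la$ be the union, over $s$, of $\lceil s^{4/3}\rceil$ independent versions of $Y_{cs\la}$, each with a new atom and a new $\zeta$. Then each such point lies in $Z_\la$ with probability $\gs1$. Describe $Z_\la$ at time $j'/\la^2$. By \eqref{eq:Y} and the convergence of $\sum s^{-2/3}$, the total weight is $O(L)$ and $|Z_\la|\ls1/(M'\la^2)$.

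Assign each of these sample points in $Z_\la$ to the test on $Z_\la$ with $\Phi=v_{r,\theta}/\alpha_r$, where $\theta$ attains the maximum in $R_r$. The threshold and the gap are $\la/2$, and the parameter is $j'$. There are $O(j)$ values of $\theta$ and of $\la$. By \eqref{eq:unc}, every test that is used has $w\le2e^{-C_2j}/M$. Lemma \ref{lem:count} bounds the contribution of these points by $O(L+\E[e^{-5j}N/M])$. With \eqref{eq:phi0} we get
\[
\E\sum_kR(x_k)^2\le C_4\Psi/n+O\big(L+\E[e^{-5j_0}N/M]\big),
\]
where $C_4$ does not depend on $n$ or $C_2$.

Insert this into \eqref{eq:step4}. Take $n\ge2\cdot10^4C_4$, and then the lower bound on $j_0$ so large that the terms containing $N/M$ add up to at most $\E[e^{-j_0}N/M]$. We obtain $\Psi\le\Psi/2+O(L)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}

Let $f$ range over the polynomials with $\|f\|_A\le1$ and $\|f\|_2^2\le1/M$. Put
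\[
\mathcal R=\E\sup_f\Big|\sum_k\varepsilon_k|f(x_k)|^2\Big|,\qquad
Q=L+\frac NM+\E\sup_f\sum_k|f(x_k)|^2 .
\]
We show that $\mathcal R\ls\sqrt{LQ}$. Symmetrization gives $Q\le L+2N/M+2\mathcal R$, so this yields
\begin{equation}\label{eq:R}
\mathcal R\ls\sqrt{NL/M}+L .
\end{equation}

Write $|z|^2=\sum_\la\phi_\la(z)$ over dyadic $\la$, where $\phi_\la(z)=\la^2\phi(z/\la)$ is smooth and supported in $\la/2\le|z|\le2\la$. At most four terms are non-zero at either of two given points. By Maurer's vector contraction inequality \cite{Mau},
\[
\mathcal R\ls\E\sup_f\sum_{k,\la}\varepsilon_{k\la}\phi_\la(f(x_k))
\]
with independent signs $\varepsilon_{k\la}$. Let the sender choose a maximizing $f$.

Choose $S\ge1$ with $16^S\asymp Q/L$. For each $s\le S$ apply Proposition \ref{prop:approx}, with $j_0$ of order $Cs$, to the four nonnegative parts of $f$, and add the approximations. Going down in $\la$, project each value onto the disc of radius $12\la$ around the preceding one. This gives known functions $F_\la^s$, and functions $\la_s^*$, with
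\[
|f-F_\la^s|\ls\la+\la_s^*,\qquad|F_\la^s-F_{2\la}^s|\le12\la,\qquad
\E\sum_k\la_s^*(x_k)^2\ls16^{-s}Q .
\]
Put $G_s(x)=F_\tau^s(x)$, where $\tau$ is the largest $\la$ with $|F_\la^s(x)|\ge C2^s\la$. Put $G_s(x)=0$ if there is none, and $G_0=0$. Then $|G_s|\asymp2^s\tau$ and $|f-G_s|\ls2^{-s}|f|+\la_s^*$.

Let $T_{k\la}^s$ be the first-order Taylor polynomial of $\phi_\la$ at $G_s(x_k)$, and let $r_\la$ be its error at $f(x_k)$. We distinguish whether or not $|f-G_s|\le|f|/10$ at $x_k$. In both cases,
\[
\sum_\la|r_\la|\ls|f-G_s|^2,\qquad\sum_\la r_\la^2/\la^2\ls16^{-s}|f|^2+(\la_s^*)^2 .
\]
Replacing $\phi_\la$ by $T_{k\la}^S$ therefore changes the expected sum by $O(4^{-S}Q)=O(\sqrt{LQ})$. Since $T_{k\la}^0=0$, it remains to treat the affine functions $\Delta_{k\la}=T_{k\la}^s-T_{k\la}^{s-1}$ for each $s$.

These are determined by the approximations at amplitudes $\gs2^{-s}\la$. If $\mathrm{cost}_\la$ is the cost of the corresponding messages, then $\sum_\la\la^2\mathrm{cost}_\la\ls s4^sL$. Order the signs by decreasing $\la$. Let $m_{k\la}$ be the conditional mean of $\varepsilon_{k\la}$ given the sample, these messages and the earlier signs. The chain rule for mutual information and Pinsker's inequality give $\sum_k\E m_{k\la}^2\le2\,\E\,\mathrm{cost}_\la$. By Cauchy--Schwarz,
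\[
\E\sum_{k,\la}|m_{k\la}\Delta_{k\la}(f(x_k))|\ls(s4^sL)^{1/2}(16^{-s}Q)^{1/2}.
\]

The variables $\varepsilon_{k\la}-m_{k\la}$ are bounded martingale differences, and the coefficients of $\Delta_{k\la}(z)=d_{k\la}+\operatorname{Re}(b_{k\la}z)$ are predictable. So the constants $d_{k\la}$ contribute nothing in expectation. Since $\|f\|_A\le1$, the linear parts contribute at most
\[
\E\max_{a\in\Gamma}\Big|\sum_{k,\la}(\varepsilon_{k\la}-m_{k\la})b_{k\la}e_a(x_k)\Big|
\ls\Big(L\,\E\sum_{k,\la}|b_{k\la}|^2\Big)^{1/2}\ls2^{-s}\sqrt{LQ}.
\]
Here we used the exponential martingale bound and $\sum_\la|b_{k\la}|^2\ls|G_s-G_{s-1}|^2(x_k)$. Summing over $s$ proves \eqref{eq:R}.

Finally, $|f|\le1$ and $\int|f|^4\le1/M$. By Talagrand's concentration inequality \cite{Tal}, the supremum in $\mathcal R$ has $L^p$-norm $O(\mathcal R+\sqrt{Np/M}+p)$. Taking the maximum over the $O(L)$ dyadic values $M\le D$ proves the proposition. \qed

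\subsection{Remarks}

\begin{itemize}
\item[(a)] \textbf{Discrete Fourier transforms.} Theorem \ref{thm:torus} also holds for independent uniform rows of the $D\times D$ discrete Fourier matrix, for every $D$. Take $\Gamma=\{0,\dots,D-1\}$ and $z_k=\lfloor Dx_k\rfloor/D$. Then
\[
f(z_k)=\sum_{m\ge0}\frac{(2\pi iD(z_k-x_k))^m}{m!}f_m(x_k),\qquad\hat f_m(a)=(a/D)^m\hat f(a).
\]
Neither norm of $f_m$ exceeds that of $f$, and $|D(z_k-x_k)|\le1$. Expand $|f(z_k)|^2$, then use polarization and the contraction principle. This transfers Proposition \ref{prop:key} to the points $z_k$.

\item[(b)] \textbf{The role of the group.} The same estimate fails for Walsh matrices \cite{BLLMR}. Our proof uses that $\Z^d$ has no torsion, most importantly in the doubling step of Lemma \ref{lem:chain}, and in (A4), where no finite subgroup has to be described.
\end{itemize}

\end{document}
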